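# EXTENSION OF THE ARTIN–MAZUR THEOREM TO ALMOST ALL MAPS AND FLOWS

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Let $f$ be a $C^r$ self-map of a closed manifold, and let $P_n(f)$ be the number of fixed points of $f^n$. Artin and Mazur [AM] bounded the number of isolated ones exponentially for a dense set of maps, and Arnold asked for an exponential bound for almost every map. With "almost every" understood in the sense of prevalence, Kaloshin and Hunt [KH] obtained the bound $\exp(Cn^{1+\delta})$. We prove the bound $\exp(Cn)$ for every finite $r>1$, and its analogue for closed orbits of $C^r$ vector fields, $2\le r<\infty$. For almost every analytic map, we show that the growth rate of $P_n(f)$ is at most the topological entropy. In particular, Bowen's equality between the two holds for almost every analytic surface diffeomorphism.*

## Introduction.

Let $M\subset\mathbb R^N$ be a closed $C^\infty$ submanifold of dimension $d\ge1$, let $W$ be a bounded tubular neighbourhood of $M$, and let $\pi:W\to M$ be the nearest-point projection. Let $r\in(1,\infty]$ or $r=\omega$. In the last case we assume that $M$ is analytic.

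A Borel subset $S$ of a topological vector space is **shy** if there is a compactly supported probability measure, called a **probe**, which vanishes on every translate of $S$ [HSY]. A property is **prevalent**, or holds **almost everywhere**, if it fails only inside a shy set. This applies directly to vector fields. A property holds for almost every $f\in C^r(M,M)$ if it holds for $\pi\circ F$, for almost every $F\in C^r(M,\mathbb R^N)$ with $F(M)\subset W$.

Let $P_n(f)=\#\operatorname{Fix}(f^n)$. For a vector field $X$, let $N_n(X)$ be the number of closed orbits of period at most $n$. Fix an arbitrary nondecreasing sequence $\psi(n)\ge1$ tending to infinity. We shall prove the following result.

**Theorem.**

*(i) Let $1<r<\infty$. For almost every $f\in C^r(M,M)$, all periodic points are hyperbolic and there is $C$ such that $P_n(f)\le e^{Cn}$ for all $n\ge1$.*

*(ii) For almost every $f\in C^\omega(M,M)$,*
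$$\limsup_{n\to\infty}\tfrac1n\log^+P_n(f)\le h_{\rm top}(f).$$
*For almost every analytic diffeomorphism of a surface, equality holds.*

*(iii) Let $2\le r<\infty$. For almost every $C^r$ vector field $X$ on $M$, all zeros and closed orbits are hyperbolic and there is $C$ such that $N_n(X)\le e^{Cn}$ for all $n\ge1$.*

*(iv) Statements (i) and (iii) hold for $r=\infty$, with $e^{Cn\psi(n)}$ in place of $e^{Cn}$.*

Shy sets have empty interior, so each property holds on a dense set. By Fubini's theorem, if one adds a random element of the probe to a given finite-parameter family, then almost surely the property holds for Lebesgue almost every parameter.

For a square matrix $L$, put
$$\gamma(L)=\min_{|\lambda|=1}|\det(\lambda-L)|.$$
Let $\gamma_n(f)$ be the minimum of $1$ and of the numbers $\gamma(Df^n(x))$, $x\in\operatorname{Fix}(f^n)$. The statements on maps rest on a bound for the degeneracy of periodic points.

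**Proposition.** *Put $\varphi(n)=1$ if $1<r<\infty$, $\varphi(n)=\psi(n)$ if $r=\infty$, and $\varphi(n)=n^{4d+4}$ if $r=\omega$. For almost every $f\in C^r(M,M)$ there is $C$ such that $\gamma_n(f)\ge e^{-Cn\varphi(n)}$ for all $n\ge1$.*

Let $\rho=\min(1,r-1)$, with $\rho=1$ for $r=\omega$. Let $G$ map an open subset of $\mathbb R^N$ to $\mathbb R^N$. An orbit segment $x_0,\dots,x_k$ of $G$, with $k\ge1$, is a **$(\delta,\eta)$-loop of length $k$** if
$$|x_i-x_j|\ge\delta\quad(0\le i<j<k),\qquad |x_k-x_0|\le\eta,\qquad \gamma(DG^k(x_0))\le\eta^\rho .$$
The proposition follows from two lemmas. The first finds such a loop in every nearly degenerate periodic orbit, using a number of scales which does not depend on the period.

**Lemma 1.** *There is $c=c(N,\rho)\ge1$ with the following property. Let $G$ be $C^1$ and of rank at most $d$ everywhere. Let $x_0$ have minimal period $p$, put $x_j=G^j(x_0)$, and let $K\ge p+1$. Assume that*

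$(*)$ *on each ball $B(x_j,1/K)$, the iterates $G^l$, $1\le l\le p$, are defined, and $DG^l$ has norm and $\rho$-Hölder constant at most $K$.*

*Let $0<\delta_0\le K^{-c}$ and $0<\delta_{i+1}\le\delta_i^2$ for $0\le i\le 2d+1$. If $\gamma(DG^p(x_0))\le\delta_{2d+2}$, then $x_0,\dots,x_k$ is a $(\delta_i^2,\delta_{i+1}^{1/2})$-loop for some $i\le2d+1$ and some divisor $k$ of $p$.*

We now describe the probes. Let $\chi:\mathbb R^N\to[0,1]$ be smooth, equal to $1$ on $B(0,2)$ and supported in $B(0,3)$. Let $Z_j$ be a maximal $2^{-j}$-separated subset of $M$. For $r\ne\omega$, the probe is the law of
$$h(x)=\sum_{j\ge0}\ \sum_{z\in Z_j}2^{-j\beta(j)}\,\chi(2^j(x-z))\,A_{j,z}(2^j(x-z)).\tag1$$
The $A_{j,z}$ are affine maps of $\mathbb R^N$ whose coefficients are independent and uniform in $[-1,1]$. For finite $r$ we take $\beta\equiv r+1$. For $r=\infty$ we take $\beta$ nondecreasing and unbounded, with $3\le\beta(t)\le3+\log(1+t)$ and $\beta(n^2)^{2d+2}=O(\psi(n))$. For each $j$ the supports have bounded overlap, so the series converges in $C^r$, uniformly in the coefficients. For $r=\omega$, the probe is the law of the entire map
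$$h(x)=\sum_{\alpha\in\mathbb N^N}u_\alpha\,\frac{x^\alpha}{|\alpha|!},\tag2$$
where the $u_\alpha$ are independent and uniform in $[-1,1]^N$. These laws have compact support.

Fix $F\in C^r(M,\mathbb R^N)$ and a compact set $W_0\subset W$. Let $\Omega_0$ be the event $(F+h)(M)\subset W_0$. On $\Omega_0$ put
$$f=\pi\circ(F+h),\qquad G=f\circ\pi:W\to M.$$
The maps $G$ are uniformly bounded in $C^{1+\rho}$ near $M$. So, for a large constant $C_0$ and $K=e^{C_0n}$, the bounds in $(*)$ hold for all $l\le n$ on every ball of radius $1/K$ centred on $M$.

**Lemma 2.** *There is $C$ such that, for $n\ge1$, $0<\delta\le K^{-2}$ and $0<\eta<1$, the probability that $\Omega_0$ occurs and $G$ has a $(\delta,\eta)$-loop in $M$ of length at most $n$ is at most*
$$\delta^{-Cb}\,\eta^{\rho/d}.$$
*Here $b=\beta(C\log(1/\delta))$ for the probe (1), and $b=n^2$ for the probe (2).*

A third lemma turns the proposition into a count.

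**Lemma 3.** *(a) If $f$ is $C^{1+\rho}$, there is $C$ such that $P_n(f)\le e^{Cn}\gamma_n(f)^{-d/\rho}$ for all $n$.*

*(b) If $f$ is analytic and $\gamma_n(f)\ge\exp(-n^A)$ for some $A$ and all large $n$, then $\limsup\frac1n\log^+P_n(f)\le h_{\rm top}(f)$.*

Katok [Kat] proved the reverse inequality $\limsup\frac1n\log^+P_n(f)\ge h_{\rm top}(f)$ for every $C^{1+\rho}$ diffeomorphism of a closed surface. With the proposition and Lemma 3, this gives all the statements of the theorem on maps. Vector fields are treated in §4.

The problem goes back to [AM]. Bowen [Bo] asked whether the growth rate of $P_n$ is generically the entropy. Kaloshin [Kal] showed that, in the sense of Baire category, even exponential growth is not generic. Arnold [Ar] posed the question for almost all parameters in typical families, and Berger [Be] gave a negative answer for Baire-generic families of finite smoothness.

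On the positive side, Yomdin [Y1] proved a quantitative Kupka–Smale theorem with superexponential bounds. Burguet [Bur] obtained the entropy as the growth rate for $C^\infty$ surface diffeomorphisms, counting only periodic points whose Lyapunov exponents stay away from zero. The closest result, and the best known to me, is that of Kaloshin and Hunt [KH]: for every $\delta>0$, prevalent diffeomorphisms satisfy $P_n\le\exp(Cn^{1+\delta})$. They use one analytic probe for all $r$, whereas the probe (1) depends on $r$. The algebraic approximation of [AM] does not apply directly to flows, and I know no earlier proof of the density statement in (iii).

Our scheme has parallels with Mourtada's work on polycycles [Mo]. There, the return map is written as a cyclic system of transitions. One repeatedly blows up and adds polynomials with universal coefficients. The precision at each stage is dictated by the preceding stage, and the number of stages is bounded by a dimension. A bound on the degeneracy then allows the transitions to be replaced by their jets. Here the scales $\delta_i$ are analogous to the blow-ups, and the replacement by jets proves Lemma 3(b). No theorem of [Mo] is used.

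Two other ideas are borrowed. The relation between periodic orbits near a fixed point and roots of unity in its spectrum is due to Shub and Sullivan [SS] and to Chow, Mallet-Paret and Yorke [CMY]. Lemma 1 is a quantitative form of it. The discretization and interpolation in Lemma 2 follow [Y1] and [KH].

Below, $C$ denotes a constant independent of $n,\delta,\eta$, which may change from line to line. In probability estimates it is also independent of $h$. The exceptional sets that occur are Borel, since they are countable combinations of projections of closed sets along compact factors.

## 1. Proof of Lemma 1.

For $a\in\mathbb Z/p$, put
$$D(a)=\max_j|x_{j+a}-x_j|.$$
Then $D(a+a')\le D(a)+D(a')$, and $D(a)>0$ for $a\neq0$. If $|x_{j+a}-x_j|<1/K$, applying the iterates of $G$ gives $D(a)\le K|x_{j+a}-x_j|$. Hence
$$|x_{j+a}-x_j|\ge K^{-1}\min(1,D(a))\qquad\text{for all }j.\tag3$$
Note also that distinct $p$-th roots of unity are more than $1/K$ apart.

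**Lemma 1.1.** *Let $k\mid q\mid q'\mid p$ with $q\ne p$, and let $0<\varepsilon\le K^{-4}$. Suppose that $D\le\varepsilon$ on the multiples of $k$, and that $D(q')\le\varepsilon D(q)$. Put $L=DG^k(x_0)$. Then some $p$-th root of unity $\zeta$ satisfies*
$$\zeta^{q/k}\ne1,\qquad \zeta^{q'/k}=1,\qquad|\det(\zeta-L)|\le K^{2N+1}\varepsilon^\rho .$$

**Proof.** Put $m=p/k$. For $j\in\mathbb Z/m$, let $y_j=x_{jk}$ and $v_j=y_{j+q/k}-y_j$. All the $y_j$ are within $\varepsilon$ of $x_0$, so $(*)$ gives
$$|v_{j+1}-Lv_j|\le K\varepsilon^\rho D(q).\tag4$$
For $\zeta^m=1$, let $\hat y(\zeta)=\frac1m\sum_j\zeta^{-j}y_j$, and define $\hat v(\zeta)$ in the same way. Then $\hat v(\zeta)=(\zeta^{q/k}-1)\hat y(\zeta)$.

We have $v_0=\sum_\zeta\hat v(\zeta)$, and $|v_0|\ge D(q)/K$ by (3). So we can choose $\zeta$ with
$$|\hat v(\zeta)|\ge D(q)/K^2>0.$$
In particular $\zeta^{q/k}\neq1$. Taking Fourier coefficients in (4), we get
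$$|(\zeta-L)\hat v(\zeta)|\le K^3\varepsilon^\rho|\hat v(\zeta)|.$$
Thus one singular value of $\zeta-L$ is at most $K^3\varepsilon^\rho$. The others are at most $K+1\le K^2$, which gives the bound on the determinant.

Finally, $|\zeta^{q'/k}-1|\,|\hat y(\zeta)|\le D(q')\le\varepsilon D(q)$, while $|\hat y(\zeta)|\ge D(q)/(2K^2)$. Therefore $|\zeta^{q'/k}-1|\le2K^2\varepsilon\le1/K$, and $\zeta^{q'/k}=1$. ∎

Let $H_i$ be the subgroup of $\mathbb Z/p$ generated by $\{a:D(a)\le\delta_i\}$. It consists of the multiples of a divisor $k_i$ of $p$, and $k_0\mid k_1\mid\dots\mid k_{2d+2}$. Every element of $H_i$ is a sum of fewer than $p$ generators. Hence
$$D\le K\delta_i\ \text{ on }H_i,\qquad D>\delta_i\ \text{ outside }H_i.\tag5$$

We claim that $k_i=k_{i+1}$ for some $i\le2d+1$. Suppose not. For $i=0,2,\dots,2d$ we then have $k_i\notin H_{i+1}$, so $D(k_i)>\delta_{i+1}$ and
$$D(k_{i+2})\le K\delta_{i+1}^2\le K\delta_0D(k_i).$$
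Apply Lemma 1.1 with $k=k_0$, $q=k_i$, $q'=k_{i+2}$ and $\varepsilon=K\delta_0$. We obtain $d+1$ roots of unity $\zeta_0,\zeta_2,\dots,\zeta_{2d}$, all for the **same** matrix $L=DG^{k_0}(x_0)$. They are distinct, because for $i<i'$ we have $\zeta_i^{k_{i'}/k_0}=1\ne\zeta_{i'}^{k_{i'}/k_0}$.

Since $L$ has rank at most $d$, we can write $\det(\lambda-L)=\lambda^{N-d}Q(\lambda)$ with $Q$ monic of degree $d$. Lagrange interpolation gives
$$1=\Big|\sum_i\frac{Q(\zeta_i)}{\prod_{i'\ne i}(\zeta_i-\zeta_{i'})}\Big|\le(d+1)K^{d+2N+1}(K\delta_0)^\rho .$$
This is false if $c$ is large, and the claim follows.

Let $k=k_i=k_{i+1}$. By (3) and (5), the points $x_0,\dots,x_{k-1}$ are separated by $\delta_i/K\ge\delta_i^2$, and
$$|x_k-x_0|\le K\delta_{i+1}\le\delta_{i+1}^{1/2}.$$
If $k=p$, then $\gamma(DG^k(x_0))\le\delta_{2d+2}\le\delta_{i+1}^{\rho/2}$ by hypothesis. If $k<p$, apply Lemma 1.1 with $q=k$, $q'=p$ and $\varepsilon=K\delta_{i+1}$. For $c$ large, it gives
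$$\gamma(DG^k(x_0))\le K^{2N+1}(K\delta_{i+1})^\rho\le\delta_{i+1}^{\rho/2}.$$
In both cases we have the required loop. ∎

## 2. Proof of Lemma 2.

### 2.1. The probability of a loop.

We may assume that $\eta\le\delta^2$, since otherwise the bound is trivial for $C\ge2$. Fix an $\eta$-dense set $\mathcal N\subset M$ with at most $C\eta^{-d}$ points.

**(a) The universal estimate in the space of jets.**

**Lemma 2.1.** *Let $B_1,B_2$ be real $N\times N$ matrices, with $B_1$ of rank at most $d$. The set of matrices $S$ with Euclidean norm $|S|\le R$ and $\gamma(B_1SB_2)\le\theta$ has volume at most $C(N,R)\,\theta^{1/d}$.*

**Proof.** We may assume that $\theta^{1/d}\le1/2$. Write $S=sS_0$ with $|S_0|=1$ and $0<s\le R$. Let $\lambda_1,\dots,\lambda_d$ be eigenvalues of $B_1S_0B_2$, including all the nonzero ones with their multiplicities. Then
$$\gamma(B_1SB_2)\ge\prod_i\big|1-s|\lambda_i|\big|.$$
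So $|1-s|\lambda_i||\le\theta^{1/d}$ for some $i$. This forces $|\lambda_i|\ge1/(2R)$ and confines $s$ to an interval of length at most $4R\theta^{1/d}$. Now integrate in polar coordinates. ∎

For $x\in M$, let $J(x)=(\xi,S)$ consist of the value and the derivative at $x$ of $F\circ\pi+h$. Then
$$f(x)=\pi(\xi),\qquad DG(x)=D\pi(\xi)\,S\,D\pi(x).$$
On $\Omega_0$, the jet $J(x)$ lies in a fixed compact set $\mathcal J=W_0\times\{|S|\le R\}$. Since $\pi$ is a submersion, the set $\{\xi\in W_0:|\pi(\xi)-z|\le\varepsilon\}$ has volume at most $C\varepsilon^d$. Thus, uniformly in $z\in M$ and in the matrix $B$,
$$\operatorname{vol}\{(\xi,S)\in\mathcal J:\ |\pi(\xi)-z|\le\varepsilon,\ \gamma(D\pi(\xi)SB)\le\theta\}\le C\varepsilon^d\theta^{1/d}.\tag6$$

**(b) The probe (1).**

Let $x_0,\dots,x_k$ be a loop with $k\le n$. Choose $y_0\in\mathcal N$ within $\eta$ of $x_0$, and put $y_l=f^l(y_0)$. Then $|y_l-x_l|\le K\eta\le\delta/4$ for $l\le k$. Hence $y_0,\dots,y_{k-1}$ are $\delta/2$-separated, and
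$$|y_k-y_0|\le3K\eta,\qquad\gamma(DG^k(y_0))\le K^C\eta^\rho.\tag7$$
Let $j$ satisfy $\delta/20<2^{-j}\le\delta/10$. There is $z\in Z_j$ such that
$$|y_{k-1}-z|\le2^{-j},\qquad |y_l-z|\ge4\cdot2^{-j}\quad(l\le k-2).\tag8$$

Now fix $k$, $y_0$, $z$ and all coefficients except those of $A_{j,z}$. Under (8), the term of index $(j,z)$ in (1) vanishes near $y_0,\dots,y_{k-2}$. By induction on $l$, the points $y_0,\dots,y_{k-1}$ are therefore the same for all values of $A_{j,z}$ for which $\Omega_0$ and (8) hold. So is the matrix $B=D\pi(y_{k-1})DG^{k-1}(y_0)$.

Near $y_{k-1}$ the cutoff equals $1$. Hence $J(y_{k-1})$ is an invertible affine function of the coefficients of $A_{j,z}$, and its conditional density is at most $C2^{Cj\beta(j)}$. By (6), the probability that $\Omega_0$, (7) and (8) all hold is at most
$$C2^{Cj\beta(j)}K^C\eta^{d+\rho/d}.$$
There are at most $Cn\eta^{-d}\delta^{-d}$ triples $(k,y_0,z)$. Since $n\le K\le1/\delta$ and $j\le C\log(1/\delta)$, summation gives the stated bound.

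**(c) The probe (2).**

Given a loop of length $k\le n$, choose $z_l\in\mathcal N$ within $\eta$ of $x_l$ for each $l<k$, and put $z_k=z_0$. The points $z_0,\dots,z_{k-1}$ are $\delta/2$-separated, and
$$|f(z_l)-z_{l+1}|\le C\eta\quad(l<k),\qquad\gamma\big(DG(z_{k-1})\cdots DG(z_0)\big)\le K^C\eta^\rho.\tag9$$

Fix such a separated tuple. The polynomial
$$q_l(x)=\prod_{i\ne l,\ i<k}\frac{|x-z_i|^2}{|z_l-z_i|^2}$$
equals $1$ at $z_l$ and has zero 1-jet at the other points. Multiplying the $q_l$ by affine maps and adding, we can prescribe all $k$ jets with a polynomial map of degree less than $2k$. As $(2n)!\le\delta^{-Cn}$, it follows that the linear part $T$ of
$$(u_\alpha)_{|\alpha|<2k}\longmapsto(J(z_0),\dots,J(z_{k-1}))$$
has a right inverse of norm at most $\delta^{-Cn}$.

The matrix $T$ has at most $Cn$ rows and $Cn^N$ columns. By the Cauchy–Binet formula for $\det(TT^t)$, one of its maximal minors has modulus at least $\delta^{Cn^2}$. Conditioning on the coefficients outside this minor, we see that the $k$ jets have joint density at most $\delta^{-Cn^2}$.

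Conditions (9) define a subset of $\mathcal J^k$ of volume at most $(C\eta^d)^kK^C\eta^{\rho/d}$. To see this, integrate first over the last jet and use (6). There are at most $(C\eta^{-d})^k$ tuples. Summing over them and over $k$ gives $\delta^{-Cn^2}\eta^{\rho/d}$. ∎

### 2.2. Proof of the proposition.

Fix $F$ and $W_0$. For each $n$, define
$$\delta_0=K^{-c},\qquad\delta_{i+1}=\delta_i^{\,C_1b_i}\quad(0\le i\le2d+1),$$
where $b_i$ is the value of $b$ in Lemma 2 at $\delta=\delta_i^2$. Take $C_1\ge2$ large. Then the probability that $\Omega_0$ occurs and there is a $(\delta_i^2,\delta_{i+1}^{1/2})$-loop of length at most $n$ is at most
$$\delta_i^{-2Cb_i+C_1b_i\rho/(2d)}\le\delta_i\le e^{-n}.$$
By the Borel–Cantelli lemma, almost surely on $\Omega_0$, none of these loops exists for large $n$.

Write $\delta_{2d+2}=e^{-t(n)}$. Then $t(n)\le Cn\varphi(n)$. For finite $r$ this holds because the $b_i$ are constant, and for $r=\omega$ because $b_i=n^2$. For $r=\infty$, induction on $i$ gives $\log(1/\delta_i)\le Cn\log^C(n+1)$. So $b_i\le\beta(n^2)$ for large $n$, and the choice of $\beta$ gives the claim.

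At a point $x$ of period $p$, the matrix $DG^p(x)$ has the eigenvalues of $Df^p(x)$ together with $N-d$ zeros. Lemma 1 therefore shows that, for large $n$, every point of minimal period $p\le n$ satisfies $\gamma(Df^p(x))>e^{-t(n)}$. Allowing $C$ to depend on $f$, we get
$$\gamma(Df^p(x))\ge e^{-Cp\varphi(p)}$$
for every periodic point, $p$ being its minimal period.

To pass to multiples of $p$, observe that $|\det(\lambda-L^m)|=\prod_{\mu^m=\lambda}|\det(\mu-L)|$, so that $\gamma(L^m)\ge\gamma(L)^m$. As $\varphi$ is nondecreasing, we obtain $\gamma_n(f)\ge e^{-Cn\varphi(n)}$.

Countably many sets $W_0$ exhaust $W$, and the probe does not depend on $F$. The exceptional set is therefore shy. ∎

## 3. Proof of Lemma 3.

Put $G=f\circ\pi$ and $K=e^{C_0n}$, as before.

**(a) Separation of periodic points.**

Let $x\ne y$ be fixed by $f^n$, with $|x-y|<1/K$. Then
$$|(I-DG^n(x))(y-x)|\le K|y-x|^{1+\rho}.$$
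Hence
$$\gamma_n(f)\le|\det(I-DG^n(x))|\le K^C|y-x|^\rho.\tag{10}$$
So $\operatorname{Fix}(f^n)$ is $K^{-C}\gamma_n(f)^{1/\rho}$-separated, which proves (a).

**(b) Replacement of the transitions by their jets.**

We use Yomdin's reparametrization theorem ([Y2], see also [Gr], [Buz]) in the following form. Let $f$ be $C^\infty$ and let $\alpha>0$. There are $\varepsilon>0$ and $C$ such that, for all $x$ and $n$, the set
$$\{y\in M:|f^j(y)-f^j(x)|<\varepsilon,\ 0\le j\le n\}$$
is covered by the images of at most $Ce^{\alpha n}$ maps $\sigma:[0,1]^d\to M$ satisfying $\|D(f^j\circ\sigma)\|\le1$ for $0\le j\le n$.

By the definition of entropy, at most $Ce^{(h_{\rm top}(f)+\alpha)n}$ such sets cover $M$. Subdividing the cubes, we obtain for every $R\in(0,1)$ a set $Y\subset M$ with
$$\#Y\le Ce^{(h_{\rm top}(f)+2\alpha)n}R^{-d},\tag{11}$$
such that every orbit stays within $R/4$ of the orbit of some point of $Y$ up to time $n$.

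Since $f$ is analytic, there are $\varepsilon_0\in(0,1)$ and $\Lambda\ge2$ such that $G$ extends holomorphically to each complex ball $B(z,\varepsilon_0)$, $z\in M$, with derivative bounded by $\Lambda$. Take
$$m=\lceil\sqrt n\,\rceil,\qquad R=\varepsilon_0\Lambda^{-m}.$$
For $l\le m$, the map $G^l$ is holomorphic on $B(z,R)$ and takes values in $B(f^l(z),\varepsilon_0)$.

Write $n=l_0+\dots+l_{q-1}$ with $q\le m$ and $1\le l_i\le m$, and put $\tau_i=l_0+\dots+l_{i-1}$. Fix $z\in Y$ and let $z_i=f^{\tau_i}(z)$. On the product of the complex balls $B(z_i,R/2)$, $0\le i<q$, consider the cyclic system
$$\Phi_i(y_0,\dots,y_{q-1})=G^{l_i}(y_i)-y_{i+1}=0,\qquad y_q=y_0.$$
The first and second derivatives of $\Phi$ are bounded by $e^{Cm}$.

Let $x\in\operatorname{Fix}(f^n)$ follow $z$ within $R/4$. It gives a zero $y^*=(f^{\tau_i}(x))_i$ of $\Phi$, and
$$\det D\Phi(y^*)=\pm\det(I-DG^n(x)).$$
We may assume that $A\ge2$. Put $E=n^A$ and $s=e^{-3E}$. For large $n$,
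$$\|D\Phi(y^*)^{-1}\|\le e^{E+Cmq}\le e^{2E},$$
and for $|y-y^*|\le3s$,
$$|\Phi(y)-D\Phi(y^*)(y-y^*)|\le\tfrac13e^{-2E}|y-y^*|.\tag{12}$$
So $y^*$ is the only zero of $\Phi$ in $B(y^*,3s)$. The balls $B(y^*,s)$ attached to different $x$ are therefore disjoint.

Replace each $G^{l_i}$ by its Taylor polynomial at $z_i$ of degree $\kappa=\lceil10E\rceil$, and call the resulting system $\widetilde\Phi$. Cauchy's estimates give, for large $n$,
$$|\widetilde\Phi-\Phi|\le C\sqrt q\,2^{-\kappa}<\tfrac13e^{-5E}.$$
On the sphere $|y-y^*|=s$, the affine map $D\Phi(y^*)(y-y^*)$ has modulus at least $e^{-5E}$. By (12) and Rouché's theorem in $\mathbb C^{qN}$, the system $\widetilde\Phi$ has exactly one zero in each ball $B(y^*,s)$. By Bézout's theorem it has at most $\kappa^{qN}$ isolated zeros.

Summing over $z\in Y$ and using (11), we find
$$P_n(f)\le\exp\big((h_{\rm top}(f)+2\alpha)n+C\sqrt n\log n\big)$$
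for large $n$. Since $\alpha$ is arbitrary, (b) follows. ∎

## 4. Proof of the theorem for vector fields.

Let $2\le r\le\infty$, so that $\rho=1$. Fix a $C^r$ vector field $X_*$ and put
$$X(x)=X_*(x)+D\pi(x)h(x),$$
with $h$ given by (1). These fields are uniformly bounded in $C^2$.

**(a) Zeros and transversals.**

Work in a finite atlas. The terms $j=0$ of (1) show that the 1-jet of $X$ at any point has a uniformly bounded density. Suppose that $X$ has a nonhyperbolic zero. Then, at some point of an $\eta$-net, $|X|\le C\eta$ and $DX$ is within $C\eta$ of a fixed compact null set of matrices. The probability of this is $C\eta^{-d}\cdot\eta^d\cdot o(1)$ as $\eta\to0$. So almost surely all zeros are hyperbolic. For $d=1$ nothing remains to be proved, and we assume $d\ge2$.

If $X_0$ has only hyperbolic zeros, some neighbourhood of them contains no closed orbit of any field $C^1$-close to $X_0$. Cover the rest of $M$ by finitely many flow boxes. We get a $C^1$-neighbourhood $\mathcal V$ of $X_0$ and finitely many smooth discs, each identified with the unit ball of $\mathbb R^{d-1}$, with two properties:

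- the discs are uniformly transverse to the fields in $\mathcal V$;
- every closed orbit of a field in $\mathcal V$ meets one of the discs at a point $x_0$ with $|x_0|\le1/4$.

By separability, countably many such $\mathcal V$ suffice. Fix $\mathcal V$ and one disc $\Sigma$, and restrict to the event $X\in\mathcal V$. Choose a small $\sigma>0$ such that successive crossings of $\Sigma$ are always more than $3\sigma$ apart in time.

**(b) Application of Lemma 1.**

Consider a closed orbit of period at most $n$ through $x_0\in\Sigma$, with $|x_0|\le1/4$. It crosses $\Sigma$ at most $Cn$ times. So there is $R\in[1/2,3/4]$ such that no crossing lies within $1/(Cn)$ of the sphere $|x|=R$.

Let $G$ be the first return map to the disc $|x|<R$. By Gronwall's inequality, an orbit starting $e^{-Cn}$-close to one of the crossings follows the closed orbit for time $n+1$, and has corresponding crossings of this disc. Hence $G$ satisfies $(*)$ with $K=e^{C_0n}$, for a uniform $C_0$. Lemma 1 applies, with $d-1$ in place of both $N$ and $d$.

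If $\delta<1/4$, a $(\delta,\eta)$-loop supplied by that lemma gives the following event.

$(**)$ An orbit starting at $x_0\in\Sigma$, $|x_0|\le1/4$, crosses $\Sigma$ within $\eta$ of $x_0$ at a time $\tau\in(0,n]$. Its crossings at times in $(0,\tau)$ are at distance at least $\delta$ from $x_0$. The holonomy $g$ along this arc satisfies $\gamma(Dg(x_0))\le\eta$.

**(c) The probability of $(**)$.**

We show that, for $\delta\le K^{-2}$, this probability is at most $\delta^{-Cb}\eta^{1/(d-1)}$, with $b=\beta(C\log(1/\delta))$. As before, we may assume that $\eta\le\delta^2$ and that $C_0$ is large.

Replace $x_0$ by a nearby point $x'$ of an $\eta$-net of $\Sigma$. The new arc ends at a time which we again call $\tau$. Its intermediate crossings are at distance at least $\delta/2$ from $x'$, and
$$|g(x')-x'|\le3K\eta,\qquad\gamma(Dg(x'))\le K^C\eta.\tag{13}$$

Choose $j$ with $\delta^2/2<2^{-j}\le\delta^2$, and choose $z\in Z_j$ within $2^{-j}$ of the point reached at time $\tau-\sigma$. An orbit which meets $B(z,10\cdot2^{-j})$ crosses $\Sigma$ after a time $\sigma+O(2^{-j})$, within $C2^{-j}$ of $g(x')$. The separation of the crossings shows that our arc meets this ball only at times $\tau-\sigma+O(2^{-j})$.

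Fix $x'$, $z$ and all coefficients except those of $A=A_{j,z}$. Let $Y$ be the field $X$ with this term omitted. On the event under consideration, $|Y(z)|$ is bounded below. Take coordinates near $z$ by projecting orthogonally onto $T_zM$, and dilate space and time by $2^j$. Write these coordinates as $(s,y)$, with the $s$-axis along $Y(z)$.

The term $A$ acts only between the discs $\Delta_\pm=\{s=\pm4,\ |y|\le4\}$. Thus
$$g=g_2\circ p_A\circ g_1.$$
Here $g_1$ is the holonomy of $Y$ from $x'$ to its first arrival on $\Delta_-$, the map $p_A$ is the passage from $\Delta_-$ to $\Delta_+$, and $g_2$ is the holonomy of $Y$ from $\Delta_+$ to $\Sigma$. The maps $g_1,g_2$ and the point $y_0=g_1(x')$ do not depend on $A$. Also $|y_0|\le3/2$, and $2^jg_2$ is uniformly bi-Lipschitz.

By Lemma 2.1 in dimension $d-1$, conditions (13) confine the 1-jet of $p_A$ at $y_0$ to a set of volume at most
$$\delta^{-C}\eta^{\,d-1+1/(d-1)}.\tag{14}$$

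It remains to bound the density of this jet. Put $a=2^{-j\beta(j)}$. In the dilated coordinates, $Y$ is within $C2^{-j}$ of the constant field $Y(z)$ in the $C^2$ norm. The added term is linear in $A$, and equals $a\big(\chi\,D\pi(z)A+O(2^{-j}|A|)\big)$ in the same norm. By the variational equations, the map $A\mapsto j^1p_A(y_0)$ is $C^1$ with differential $a(T+O(2^{-j}))$. Here $T(A)$ is the 1-jet at $y_0$ of
$$y\longmapsto|Y(z)|^{-1}\int\chi(s,y)\,A^\perp(s,y)\,ds,$$
and $A^\perp$ is the $y$-component of $A$.

We have $\int\chi(s,y_0)\,ds\ge1$. Taking $A$ independent of $s$, we see that $T$ is onto, with a uniformly bounded right inverse. Choose a maximal minor of $T$ which is bounded below, and fix the coefficients outside it. On each resulting convex slice, the jet map is injective and has Jacobian at least $a^{d(d-1)}/C$. The density is therefore at most $Ca^{-d(d-1)}\le\delta^{-Cb}$.

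Multiply this by (14), and sum over the $C\eta^{-(d-1)}$ points $x'$ and the $C\delta^{-2d}$ points $z$. This gives the announced bound.

**(d) End of the proof.**

Choose the scales $\delta_i$ as in §2.2, with (c) in place of Lemma 2. By (b) and the Borel–Cantelli lemma, the following holds almost surely for all large $n$: every closed orbit of period at most $n$ has a Poincaré map $g$ with
$$\gamma(Dg)>e^{-t(n)},\qquad t(n)\le Cn\varphi(n).$$
In particular, all closed orbits are hyperbolic.

To each such orbit attach a pair $(x_0,\tau)$, where $x_0$ is a crossing of one of the discs with $|x_0|\le1/4$, and $\tau$ is the minimal period. Suppose that two pairs on the same disc are at distance less than $K^{-C}e^{-t(n)}$, with $C$ large. Then their points are fixed by the same holonomy, and the estimate (10) for this holonomy forces them to coincide. Hence
$$N_n(X)\le Cn\big(K^Ce^{t(n)}\big)^d\le e^{Cn\varphi(n)}$$
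for large $n$. Increasing $C$ covers the remaining values of $n$. This proves (iii) and completes (iv). ∎

The argument does not remove the factor $\psi(n)$ for $r=\infty$. It needs independent perturbations at scale $e^{-Cn}$, and in a $C^\infty$ probe of the form (1) these are superexponentially small. Whether almost every $C^\infty$ map satisfies $P_n(f)\le e^{Cn}$ is left open.
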